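\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Periodic actions of complex Lie groups}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
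A locally free holomorphic action of a complex Lie group on a compact
complex manifold is called periodic if all its orbits are compact.
Holmann proved that the orbits of a periodic action of $\C$ have
bounded volume. On a K\"ahler manifold, the same is true for any group.
We show that Holmann's theorem fails for $\C^k$, for every $k\geq 2$,
even on manifolds with trivial canonical bundle. More generally, for a
simply connected group with reductive Lie algebra, all periodic actions
have orbits of bounded volume if and only if the center has dimension at
most one. As an application, we show that the theorem of Amerik and
Campana on orbit closures does not extend to non-K\"ahler manifolds.
\end{abstract}

{\small\tableofcontents}

\section*{Introduction}

The periodic orbit problem asks whether the orbits of a locally free
action on a compact manifold have bounded volume, provided that all of
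them are compact. For flows on 3-manifolds this is a theorem of Epstein
(\cite{E1}). In higher dimension there are counterexamples, due to
Sullivan and Thurston (\cite{Su}) and to Epstein and Vogt (\cite{EV}).

Holomorphic actions are more rigid. Holmann proved in 1977 that
a holomorphic flow on a compact complex manifold with all orbits
elliptic curves comes from an action of a single elliptic curve
(\cite{H1}). Thus, the holomorphic periodic orbit problem has a positive
solution for the group $\C$, in any dimension and with no metric
assumptions. Compactness of the manifold is necessary here (\cite{Mu}).

For groups of higher dimension, the known results come from
foliation theory (see \cite{H2}). The volume is bounded if the
manifold is K\"ahler (\cite{EMS}, see also \cite{P}), or if the orbits
have complex codimension one (\cite{K}). As far as we know, the general
problem has remained open, even for two commuting vector fields.

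We solve it in the negative. We construct a locally free holomorphic
action of $\C^2$ on a compact complex manifold, such that all orbits are
compact tori, and their volume is unbounded (Theorem \ref{main}).
By Holmann's theorem, the dimension of the group is the smallest
possible. We also find exactly which simply connected groups with
reductive Lie algebra have actions of this kind
(Theorem \ref{reductive}).

An action carries more structure than its orbit foliation, because it
gives a holomorphic trivialization of the tangent bundle to the leaves.
In rank one, this trivialization forces the periods to be constant.
In rank two, we use the twistor family of a torus, due to Blanchard and
Atiyah, whose periods move along lines in $\C^2$. This family has a
$\C^2$-action which is locally free outside of one fiber, and trivial on
this fiber. We remove the fixed points by passing to a fiber bundle over
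the twistor family. The structure group of this bundle contains a
Heisenberg group, and the new orbits are the orbits of its center. The
idea of letting long orbits converge to the central direction in a
Heisenberg group is Thurston's (see \cite{Su}).

\section{Stability of periodic actions}

\subsection{Periodic actions and Holmann's theorem}

All manifolds and all acting groups are assumed to be connected.

\begin{definition}
A holomorphic action of a complex Lie group $G$ on a compact complex
manifold $X$ is {\bf periodic} if the stabilizer $\Gamma_x$ of each point
$x\in X$ is a cocompact lattice in $G$. Equivalently, the action is
locally free, and its orbits are compact. Fix a Haar measure on $G$, and
put $\vol(x):=\vol(G/\Gamma_x)$. A periodic action is {\bf stable} if the
function $\vol$ is bounded on $X$.
\end{definition}

\begin{remark}\label{riem}
Choose a Hermitian metric on $X$. Since $X$ is compact, the ratio of
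$\vol(x)$ to the Riemannian volume of $Gx$ is bounded between two positive
constants. By \cite{E2}, stability is therefore equivalent to each of the
following conditions: the space $X/G$ is Hausdorff; all orbits have
finite holonomy.
\end{remark}

The following standard lemma describes the stabilizers near a generic orbit.

\begin{lemma}\label{generic}
For any periodic action there exist a point $x\in X$, a ball
$\Delta\ni x$ transversal to $Gx$ and of complementary dimension, and a
continuous family of homomorphisms $\rho_y:\Gamma_x\to G$, $y\in\Delta$,
such that $\rho_x$ is the inclusion and $\rho_y(\Gamma_x)\subset\Gamma_y$.
\end{lemma}

\begin{proof}
In any foliation, the leaves with trivial holonomy are dense
(\cite{EMT}). Take $x$ on such a leaf. The cocompact lattice $\Gamma_x$
has a finite presentation. For a generator $\gamma$ and $y\in \Delta$
close to $x$, write $\gamma y=g(y)h(y)$, with $g(y)\in G$ close to $1$
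and $h(y)\in\Delta$. The germ $h$ is a holonomy map, hence $h(y)=y$.
Put $\rho_y(\gamma):=g(y)^{-1}\gamma\in\Gamma_y$. Each relation, evaluated
on these elements, gives an element of $\Gamma_y$ close to $1$. Since the
action is locally free, this element equals $1$ once $\Delta$ is small
enough.
\end{proof}

We recall Holmann's theorem with a proof, which shows where the
dimension of the group is used.

\begin{theorem}[\cite{H1}]\label{holmann}
A periodic action of $\C$ factors through an elliptic curve
$\C/\Lambda$. In particular, it is stable.
\end{theorem}

\begin{proof}
The set of all periods $\Pi:=\bigcup_y\Gamma_y$ is the projection of the
analytic set $\{(t,y)\in\C\times X\mid ty=y\}$. By Remmert's proper mapping
theorem, $\Pi$ is analytic in $\C$. Since $0$ is an isolated point of
$\Pi$, the set $\Pi$ is discrete. Therefore, the family $\rho_y$ of Lemma
\ref{generic} is constant. Then $\Lambda:=\Gamma_x$ acts trivially on the
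open set $\C\cdot\Delta$, and hence on $X$.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{main}
There exist a compact complex manifold $X$, a periodic action of $\C^2$
on $X$, and a surjective invariant holomorphic map $s:X\to\C P^1$, such
that for the Lebesgue measure on $\C^2$ one has
\begin{equation}\label{volume}
\vol(x)=
\begin{cases}
\left(1+|s(x)|^{-4}\right)^2, & s(x)\neq 0,\\
1, & s(x)=0.
\end{cases}
\end{equation}
In particular, this action is not stable. The manifold $X$ can be chosen
to have trivial canonical bundle.
\end{theorem}

Theorem \ref{main} is proven in Section \ref{construction}.

\begin{theorem}\label{reductive}
Let $G=S\times\C^k$, where $S$ is a simply connected complex semisimple
Lie group, possibly trivial. Then all periodic actions of $G$ are stable
if and only if $k\leq 1$.
\end{theorem}

Theorem \ref{reductive} is proven in Section \ref{last}.

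\begin{remark}
Our manifold has dimension 219, and we do not claim that this is minimal.
Nor do we have a classification similar to Theorem \ref{reductive}
for non-reductive Lie algebras.
\end{remark}

Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold.
Amerik and Campana proved that there is a meromorphic map to a compact
variety whose fiber through a very general point is the Zariski closure
of the $f$-orbit of this point (\cite{AC}). The K\"ahler assumption
cannot be removed, even if $f$ preserves a holomorphic volume form.

\begin{corollary}
There exist a compact complex manifold $X$ with trivial canonical bundle
and an automorphism $f\in\operatorname{Aut}^0(X)$, such that the Zariski
closures of very general $f$-orbits are compact 2-dimensional tori
outside of a set of measure zero, and are not the fibers of any meromorphic
map from $X$ to a compact variety.
\end{corollary}

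\begin{proof}
Take $X$ from Theorem \ref{main}. For each $x\in X$, almost every
$t\in\C^2$ generates a dense subgroup of $\C^2/\Gamma_x$. By Fubini's
theorem, some $t$ has this property for almost all $x$. Let $f$ be the
action of $t$. For almost all $x$, the Zariski closure of the $f$-orbit of
$x$ is then the torus $\C^2\cdot x$. By Hironaka's flattening theorem, the
general fibers of a meromorphic map of compact varieties belong to a
compact family of cycles, hence their volume is bounded. However, by
\eqref{volume} and Remark \ref{riem}, the volume of $\C^2\cdot x$ is
unbounded on any subset of full measure.
\end{proof}

\section{Twistor families and parallelizable manifolds}

The manifold $X$ of Theorem \ref{main} is a holomorphic fiber bundle.
In this section we describe its base and its fiber. Further on, $E$
denotes the elliptic curve $\C/\Z[i]$.

\subsection{The twistor family of a torus}\label{twistor}

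The following construction goes back to \cite{Bl} and \cite{At}. For
$\lambda=(\lambda_1,\lambda_2)\in\C^2$, put
$j(\lambda):=(\bar\lambda_2,-\bar\lambda_1)$. The map $j$ is an antilinear
isometry, and $j(\lambda)$ is Hermitian orthogonal to $\lambda$. Therefore,
\begin{equation}\label{similarity}
|a\lambda+b\,j(\lambda)|^2=(|a|^2+|b|^2)\,|\lambda|^2,\qquad a,b\in\C.
\end{equation}

Consider the total space of $\mathcal O(2)^{\oplus 2}$ over $\C P^1$. It
has coordinates $(w_1,w_2,s)$ for $s\neq\infty$, and
$(\tilde w_1,\tilde w_2,s^{-1})$ for $s\neq 0$, where $\tilde w=s^{-2}w$.
Let $\lambda\in\Z[i]^2$ act on it by the fiberwise translation
\begin{equation}\label{deck}
w\mapsto w+\lambda+s^2j(\lambda),\qquad
\tilde w\mapsto\tilde w+s^{-2}\lambda+j(\lambda).
\end{equation}
These maps are holomorphic, and by \eqref{similarity} they form a lattice
in each fiber. The quotient is a compact complex threefold $Z$, with a
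submersion $s:Z\to\C P^1$ whose fibers are complex tori. We write
$Z_0:=s^{-1}(0)$ and $Z^*:=Z\setminus Z_0$.

\begin{claim}\label{base}
The commuting holomorphic vector fields
\[
v_m:=s^2\frac{\partial}{\partial w_m}=\frac{\partial}{\partial\tilde w_m},
\qquad m=1,2,
\]
define a locally free action of $\C^2$ on $Z^*$. Its orbits are the
fibers of $s$, and the stabilizers are lattices of covolume
$(1+|s|^{-4})^2$.
\end{claim}

\begin{proof}
The action is by translations in $\tilde w$. By \eqref{deck}, the stabilizer
is the image of $\Z[i]^2$ under $\lambda\mapsto s^{-2}\lambda+j(\lambda)$.
By \eqref{similarity}, this map is a similarity of $\R^4$ with ratio
$(1+|s|^{-4})^{1/2}$.
\end{proof}

The non-zero periods sweep out affine lines in $\C^2$ which stay away from
the origin. This is why the proof of Theorem \ref{holmann} has no
analogue for $\C^2$. The action on $Z$ is not periodic, because $v_1$ and
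$v_2$ have a double zero along $Z_0$. We shall cancel this zero against a
double pole of a connection.

\subsection{A parallelizable manifold}

Let $e_1,\dots,e_8$ be the standard basis of $\C^8$, and
$\varepsilon:\C^8\to\C$ the last coordinate. Consider the group
\[
J:=\{g\in\SL(8,\C)\mid ge_1=e_1,\ \varepsilon\circ g=\varepsilon\}.
\]
Denote by $N$ the matrix unit $x\mapsto\varepsilon(x)e_1$. It lies in the
Lie algebra of $J$ and commutes with $J$.

\begin{proposition}\label{fiber}
There exists a compact complex manifold $F$ with a holomorphic action of
$J$, such that $\exp(tN)$, $t\in\C$, defines a free action of $E$ on
$F$. Moreover, $F$ has a $J$-invariant holomorphic volume form.
\end{proposition}

\begin{proof}
We have $J=H\rtimes\SL(6,\C)$, where $H$ is the Heisenberg group of
matrices
\[
(a,b,c):=\begin{pmatrix}1&b&c\\0&\mathrm{Id}_6&a\\0&0&1\end{pmatrix}.
\]
Here $a$ is a column and $b$ is a row. We enlarge $H$ to the group
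$\hat H:=\Mat_6(\C)\times\Mat_6(\C)\times\C$, with the product
\[
(a,b,c)(a',b',c')=\bigl(a+a',\ b+b',\ c+c'+\tr(ba')\bigr).
\]
The group $\SL(6,\C)$ acts on $\hat H$ by the automorphisms
$(a,b,c)\mapsto(ga,bg^{-1},c)$. Put $\hat J:=\hat H\rtimes\SL(6,\C)$.
Placing $a$ in the first column of a zero matrix, and $b$ in the first
row, we embed $J$ into $\hat J$. The element $\exp(tN)$ becomes the
central element $(0,0,t)$.

Let $D$ be a central division algebra of degree 6 over $\Q(i)$, and
$R\subset D$ a $\Z[i]$-order. Then $R$ is a lattice in
$D\otimes_{\Q(i)}\C\cong\Mat_6(\C)$, and $\tr(R)\subset\Z[i]$. Hence
$R\times R\times\Z[i]$ is a cocompact lattice in $\hat H$. It is preserved
by the group $R^1$ of elements of $R$ of determinant one. Since $D$ is a
division algebra, $R^1$ is a cocompact lattice in $\SL(6,\C)$
(\cite{BHC}). We obtain a cocompact lattice
\[
\hat\Gamma:=(R\times R\times\Z[i])\rtimes R^1\subset\hat J.
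\]
Put $F:=\hat J/\hat\Gamma$. The central element $(0,0,t)$ fixes a point of
$F$ if and only if it lies in $\hat\Gamma$, that is, if $t\in\Z[i]$.
Finally, the adjoint representation of $\hat J$ has determinant one.
Therefore, $\hat J$ has a bi-invariant holomorphic volume form, and it
descends to $F$.
\end{proof}

Notice that $\dim_\C F=35+36+36+1=108$.

\section{Connections with a central pole}

In this section we construct a family of $J$-bundles on $E$, parametrized
by $s\in\C$ and trivialized for $s\neq 0$. At $s=0$, the trivial connection
has a double pole with leading coefficient $N$. We obtain this family
from a filtration, as in the Rees construction of non-abelian Hodge
theory (\cite{Si}). A filtration satisfying Griffiths transversality would
give a simple pole. Our filtration violates this condition, and the
defect is exactly $N$.

\subsection{A flag of subbundles on an elliptic curve}

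We denote by a prime the derivative with respect to the flat coordinate
$z$ on $E$.

\begin{lemma}\label{flag}
There exist holomorphic subbundles
$\mathcal S\subset\mathcal T\subset E\times\C^8$, of rank 3 and 5,
with the following properties.
\begin{enumerate}
\item[(i)] For each $z\in E$, one has $e_1\notin\mathcal T_z$ and
$\varepsilon|_{\mathcal S_z}\neq 0$.
\item[(ii)] For each local holomorphic section $\sigma$ of $\mathcal S$,
the vector $\sigma'-\varepsilon(\sigma)e_1$ lies in $\mathcal T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $E$ into $\C P^2$ as a cubic, and let
$\mathcal L\subset E\times\C^3$ be the tautological line bundle. If $u$ is
a local frame of $\mathcal L$, the vectors $u,u'$ are linearly independent
at each point, because the embedding is an immersion. Choose linear forms
$\ell_1,\ell_2$ on $\C^3$ with no common zero on the cubic.

Consider the 8-dimensional space $\C e\oplus\C f\oplus\C^3\oplus\C^3$,
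with the linear form $(\alpha,\beta,p,q)\mapsto\ell_1(p)+\ell_2(q)$. This
form is non-zero and vanishes on $e$. Therefore, we may identify this space
with $\C^8$ in such a way that $e$ becomes $e_1$, and the form becomes
$\varepsilon$.

Put $\mathcal S:=\C f\oplus\mathcal L\oplus\mathcal L$. It has a local
frame $f$, $\sigma_1:=(0,0,u,0)$, $\sigma_2:=(0,0,0,u)$. Let $\mathcal T$
be spanned by
\begin{equation}\label{five}
f,\quad\sigma_1,\quad\sigma_2,\quad
\sigma_1'-\varepsilon(\sigma_1)e_1,\quad
\sigma_2'-\varepsilon(\sigma_2)e_1.
\end{equation}
The map $\sigma\mapsto\sigma'-\varepsilon(\sigma)e_1$ is
$\mathcal O_E$-linear modulo $\mathcal S$, and it vanishes on $f$.
Therefore, $\mathcal T$ does not depend on the choice of $u$, and (ii)
holds. The five vectors \eqref{five} are linearly independent modulo $e_1$
at each point. Hence $\mathcal T$ is a subbundle of rank 5, and
$e_1\notin\mathcal T_z$. Finally, the functions
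$\varepsilon(\sigma_m)=\ell_m(u)$ have no common zero.
\end{proof}

We use the same letters for the pullbacks of $\mathcal S$ and $\mathcal T$
to $\C$.

\begin{definition}
An {\bf adapted frame} on an open set $U\subset\C$ is a holomorphic map
$\Phi:U\to J$ such that
\[
\Phi\langle e_6,e_7,e_8\rangle=\mathcal S,\qquad
\Phi\langle e_4,\dots,e_8\rangle=\mathcal T.
\]
\end{definition}

\begin{claim}\label{frames}
Each point of $\C$ has a neighbourhood with an adapted frame.
\end{claim}

\begin{proof}
By Lemma \ref{flag} (i), there is a local holomorphic frame
$\varphi_1,\dots,\varphi_8$ of $\C^8$ with $\varphi_1=e_1$ and
$\varepsilon(\varphi_8)=1$, such that the last three vectors span
$\mathcal S$, and the last five span $\mathcal T$. For $2\leq m\leq 7$,
replace $\varphi_m$ by $\varphi_m-\varepsilon(\varphi_m)\varphi_8$.
Then rescale $\varphi_2$ to make the determinant equal to one. The matrix
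with columns $\varphi_m$ is an adapted frame.
\end{proof}

\subsection{Singular gauge transformations}

For $s\in\C^*$, put
\[
\delta(s):=\diag(s^{-1},s^{-1},s^{-1},1,1,s,s,s),\qquad
\delta_0(s):=\diag(s^{-1},1,\dots,1,s).
\]
Given an adapted frame $\Phi$ on $U$, define
\[
\gamma_\Phi(z,s):=\delta_0(s)\,\Phi(z)\,\delta(s)^{-1},
\qquad (z,s)\in U\times\C^*.
\]
This matrix has determinant one, and it preserves $e_1$ and $\varepsilon$.
Hence $\gamma_\Phi$ takes values in $J$.

\begin{proposition}\label{pole}
Let $\Phi$ be an adapted frame on $U$.
\begin{enumerate}
\item[(i)] The map
$B_\Phi:=s^2\,\gamma_\Phi^{-1}\,\partial_z\gamma_\Phi$ extends to a
holomorphic map from $U\times\C$ to the Lie algebra of $J$, and
$B_\Phi(z,0)=N$.
\item[(ii)] Let $z_0\in U$, $\mu\in\Z[i]$, $c\in\C$, and let $\Psi$ be an
adapted frame near $z_0+\mu$. Then
\[
\gamma_\Phi(z,s)^{-1}\,\gamma_\Psi(z+\mu+cs^2,s)
\]
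extends to a holomorphic map from a neighbourhood of $(z_0,0)$ to $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
We divide the matrices into blocks according to $8=3+2+3$. Conjugation
$M\mapsto\delta M\delta^{-1}$ multiplies the block in position $(p,q)$ by
$s^{p-q}$. Both $J$ and its Lie algebra are closed in $\Mat_8(\C)$, so it
suffices to extend our maps as matrix-valued functions.

\medskip

{\bf Step 1.} We have $B_\Phi=s^2\,\delta\,\theta\,\delta^{-1}$, where
$\theta:=\Phi^{-1}\Phi'$. This is a polynomial in $s$. Its value at $s=0$
is the block $(1,3)$ of $\theta$, with zeros in all other positions. For
$m=6,7,8$, the vector $\Phi e_m$ is a section of $\mathcal S$. Since $\Phi$
preserves $e_1$ and $\varepsilon$, Lemma \ref{flag} (ii) gives
\[
\theta e_m\equiv\varepsilon(e_m)\,e_1
\mod\langle e_4,\dots,e_8\rangle,\qquad m=6,7,8.
\]
This means that $B_\Phi(z,0)=N$, and proves (i).

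\medskip

{\bf Step 2.} Suppose that $c=0$. The bundles $\mathcal S,\mathcal T$
are $\Z[i]$-periodic. Therefore, the matrix
$M(z):=\Phi(z)^{-1}\Psi(z+\mu)$ preserves the subspaces
$\langle e_6,e_7,e_8\rangle$ and $\langle e_4,\dots,e_8\rangle$. In other
words, its blocks $(p,q)$ with $p<q$ vanish. Then
\[
\gamma_\Phi(z,s)^{-1}\gamma_\Psi(z+\mu,s)=\delta(s)M(z)\delta(s)^{-1}
\]
is a polynomial in $s$, which proves (ii) in this case.

\medskip

{\bf Step 3.} For general $c$, the map in (ii) is the product of
\[
\gamma_\Phi(z,s)^{-1}\gamma_\Phi(z+cs^2,s)
\quad\text{and}\quad
\gamma_\Phi(z+cs^2,s)^{-1}\gamma_\Psi(z+cs^2+\mu,s).
\]
The second factor extends by Step 2. The first factor is $g(1)$, where
\[
g(\tau):=\gamma_\Phi(z,s)^{-1}\gamma_\Phi(z+\tau cs^2,s),
\qquad \tau\in[0,1].
\]
The function $g$ solves the linear differential equation
\[
\frac{dg}{d\tau}=c\,g(\tau)\,B_\Phi(z+\tau cs^2,s),\qquad g(0)=\mathrm{Id}.
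\]
By (i), the coefficients of this equation are holomorphic in $(z,s)$ in a
full neighbourhood of $(z_0,0)$. Its solution is therefore holomorphic in
$(z,s)$ in this neighbourhood.
\end{proof}

\section{An unstable action of $\C^2$}\label{construction}

We can now prove Theorem \ref{main}. Let $Z$ be the threefold of
Subsection \ref{twistor}, and $F$ the manifold of Proposition \ref{fiber}.

\medskip

{\bf Step 1. The manifold.} By Claim \ref{frames}, we can cover $Z_0$ by
open sets $V_\alpha\subset Z\setminus s^{-1}(\infty)$, each equipped with a
branch $(w_1,w_2)$ of the fiber coordinates, and with adapted frames
$\Phi_1$ on $w_1(V_\alpha)$ and $\Phi_2$ on $w_2(V_\alpha)$. Define
holomorphic maps
\[
g_\alpha:=\bigl(\gamma_{\Phi_1}(w_1,s),\ \gamma_{\Phi_2}(w_2,s)\bigr):\
V_\alpha\setminus Z_0\longrightarrow J\times J.
\]
By \eqref{deck}, two branches of $w_m$ differ locally by $\mu+cs^2$, with
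$\mu\in\Z[i]$ and $c$ constant. Proposition \ref{pole} (ii) implies that
$g_\alpha^{-1}g_\beta$ extends to a holomorphic map
$V_\alpha\cap V_\beta\to J\times J$.

The maps $g_\alpha$ and $g_\alpha^{-1}g_\beta$ form a cocycle for the
covering of $Z$ by $Z^*$ and the sets $V_\alpha$. Indeed, the cocycle
identities are obvious outside of $Z_0$, and they hold on $Z_0$ by
continuity. Let $X\to Z$ be the associated holomorphic bundle with fiber
$F\times F$. It is a compact complex manifold of dimension
$3+2\cdot108=219$. Explicitly, $X$ is glued from $Z^*\times F\times F$ and
the charts $V_\alpha\times F\times F$. If $(y_1^*,y_2^*)$ denotes the point
of the fiber in the first chart, and $(y_1,y_2)$ the point in the chart
over $V_\alpha$, the gluing is
\begin{equation}\label{gluing}
y_m^*=\gamma_{\Phi_m}(w_m,s)\,y_m,\qquad m=1,2.
\end{equation}
We denote the composition $X\to Z\to\C P^1$ again by $s$.

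\medskip

{\bf Step 2. The vector fields.} Lift $v_1,v_2$ to commuting vector fields
$\xi_1,\xi_2$ on $Z^*\times F\times F$, using the product structure. For
an element $B$ of the Lie algebra of $J$, denote by $B^{(m)}$ the vector
field of the flow $\exp(tB)$, acting on the $m$-th factor of $F\times F$.

Along the flow of $\xi_m$, the points $y_1^*,y_2^*$, the function $s$ and
the coordinate $w_{3-m}$ are constant, and $dw_m/dt=s^2$. Differentiating
$y_m=\gamma_{\Phi_m}(w_m,s)^{-1}y_m^*$, we find that in the chart over
$V_\alpha$
\begin{equation}\label{fields}
\xi_m=s^2\frac{\partial}{\partial w_m}-B_{\Phi_m}(w_m,s)^{(m)}.
\end{equation}
By Proposition \ref{pole} (i), the right hand side is holomorphic on the
whole chart. Therefore, $\xi_1$ and $\xi_2$ extend to holomorphic vector
fields on $X$. They commute and annihilate $s$, because this is true on a
dense open set. Since $X$ is compact, they generate a holomorphic action
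of $\C^2$ preserving $s$.

\medskip

{\bf Step 3. The orbits.} On $Z^*\times F\times F$, the group $\C^2$ acts
through the first factor. By Claim \ref{base}, the stabilizers are
lattices of covolume $(1+|s|^{-4})^2$.

For $s=0$, \eqref{fields} and Proposition \ref{pole} (i) give
$\xi_m=-N^{(m)}$. Thus, $(t_1,t_2)\in\C^2$ preserves each fiber of $X\to Z$
over $Z_0$, and acts on it by
\[
(y_1,y_2)\mapsto\bigl(\exp(-t_1N)\,y_1,\ \exp(-t_2N)\,y_2\bigr).
\]
By Proposition \ref{fiber}, the stabilizer of each such point is
$\Z[i]^2$, a lattice of covolume one. We have shown that the action is
periodic, and that \eqref{volume} holds.

\medskip

{\bf Step 4. The canonical bundle.} Let $C\to\C P^1$ be the smooth compact
hyperelliptic curve $r^2=s^{12}-1$. Since $s:X\to\C P^1$ is a submersion
with connected fibers, $X_C:=X\times_{\C P^1}C$ is a connected compact
manifold. The action of $\C^2$ lifts to $X_C$, with the same stabilizers.

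The form $ds/r$ has zeros of order 4 at the two points of $C$ over
$\infty$, and no other zeros or poles. Hence
\[
\frac{ds}{r}\wedge dw_1\wedge dw_2
=\frac{s^4\,ds}{r}\wedge d\tilde w_1\wedge d\tilde w_2
\]
is a holomorphic volume form on $Z\times_{\C P^1}C$. The manifold $X_C$ is
a bundle over this threefold, and its structure group preserves a
holomorphic volume form on the fiber (Proposition \ref{fiber}).
Therefore, the canonical bundle of $X_C$ is trivial. Theorem \ref{main} is
proven. \qed

\section{Groups with reductive Lie algebra}\label{last}

It remains to prove Theorem \ref{reductive}. We use three classical
results on a complex semisimple group $S$.
\begin{enumerate}
\item[(a)] $S$ contains a cocompact lattice (\cite{Bo}).
\item[(b)] If $\Gamma\subset S$ is a cocompact lattice, any homomorphism
$\Gamma\to S$ sufficiently close to the inclusion is conjugate to it
(\cite{W}).
\item[(c)] Any lattice in $S\times\C^k$ intersects $\C^k$ in a lattice
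(\cite[Corollary 8.28]{R}).
\end{enumerate}
The theorems quoted in (b) and (c) apply because $S$, as a real Lie group,
has no compact factors and no factors of dimension 3.

Suppose that $k\geq2$. Take a cocompact lattice $\Gamma\subset S$, and let
$X$ be as in Theorem \ref{main}. The product action of
$S\times\C^2\times\C^{k-2}$ on $(S/\Gamma)\times X\times E^{k-2}$ is periodic
and not stable. Theorem \ref{reductive} is now implied by the following
proposition.

\begin{proposition}
For $k\leq1$, any periodic action of $G=S\times\C^k$ on a compact complex
manifold $X$ is stable.
\end{proposition}

\begin{proof}
{\bf Step 1.} If $k=1$, the action of the factor $\C$ is periodic by (c).
By Theorem \ref{holmann}, it factors through an elliptic curve. Dividing
$G$ by a discrete central subgroup which acts trivially does not affect
stability. Therefore, we may assume that $G=S\times A$, where $A$ is an
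elliptic curve or a point.

\medskip

{\bf Step 2.} Take $x$, $\Delta$ and $\rho_y$ as in Lemma \ref{generic}, and
put $\Gamma:=\Gamma_x$. Write $\rho_y=(\pi_y,\chi_y)$, with
$\pi_y:\Gamma\to S$ and $\chi_y:\Gamma\to A$. Since $A$ is compact,
$\pi:=\pi_x$ has finite kernel, and $\pi(\Gamma)$ is a cocompact lattice in
$S$. A Lie group has no small finite subgroups, so $\pi_y$ is trivial on
$\ker\pi$ for $y$ close to $x$. By (b), after shrinking $\Delta$, we have
$\pi_y=h_y\pi h_y^{-1}$ for some $h_y\in S$.

\medskip

{\bf Step 3.} Since $\Gamma$ is finitely generated, $\Hom(\Gamma,A)$ is a
compact complex Lie group, possibly disconnected. For
$\chi\in\Hom(\Gamma,A)$, put $\rho^\chi:=(\pi,\chi):\Gamma\to G$. Consider
the compact analytic set
\[
Y:=\{(\chi,y)\in\Hom(\Gamma,A)\times X\mid
\rho^\chi(\Gamma)\subset\Gamma_y\}.
\]
The group $\Gamma$ acts holomorphically on $G\times Y$ by
$(g,\chi,y)\mapsto(g\rho^\chi(\gamma)^{-1},\chi,y)$. Projecting to $S$, we
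see that this action is properly discontinuous and cocompact. The map
$(g,\chi,y)\mapsto gy$ is $\Gamma$-invariant, and gives a holomorphic map of
compact complex spaces
\[
(G\times Y)/\Gamma\longrightarrow X.
\]
By Step 2, $(\chi_y,h_y^{-1}y)\in Y$ for all $y\in\Delta$. Hence the image
of this map contains the open set $G\cdot\Delta$. By Remmert's theorem the
image is analytic, and therefore it is equal to $X$.

We obtain that every stabilizer contains a conjugate of one of the
lattices $\rho^\chi(\Gamma)$. The covolume of each of these lattices is at
most $\vol(S/\pi(\Gamma))\cdot\vol(A)$. This bounds the function $\vol$ on
$X$.
\end{proof}

\end{document}
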